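\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\setlist[enumerate]{label=(\alph*),itemsep=1pt}

\title{Isomorphism for Tournaments in Time $n^{O(\sqrt{\log n})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic isomorphism test for $n$-vertex tournaments of twin width at most $k$ that runs in time $k^{O(\sqrt{\log k})}n^{O(1)}$. This improves the bound $k^{O(\log k)}n^{O(1)}$ of Grohe and Neuen. The gain comes from a faster algorithm for arbitrary tournaments, with running time $n^{O(\sqrt{\log n})}$. The exponent $O(\log n)$ obtained by Babai and Luks in 1983 had so far been lowered only by a power of $\log\log n$.

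The algorithm combines Weisfeiler-Leman refinement with computations in solvable groups. Its analysis rests on a structure theorem: in the primitive case, individualizing $O(\sqrt{\log n})$ vertices reduces the problem to tournaments with at most $n^{0.99}$ vertices.
\end{abstract}

\section{Introduction}

The automorphism group of a tournament has odd order and is therefore solvable \cite{FeitT63}. Babai and Luks \cite{BabaiL83} used this fact, together with the methods of Luks \cite{Luks82}, to solve the tournament isomorphism problem (TI) in time $n^{O(\log n)}$. Their algorithm guesses the image of one vertex and recurses on its in- and out-neighborhood, so it pays a factor of $n$ each time the instance is halved. This bound was not affected by Babai's quasipolynomial algorithm for general graphs \cite{Babai16}. It has been beaten only in two very recent preprints, which also treat general graphs. Chen and Li \cite{ChenL26} obtain time $n^{o(\log n)}$, and Hajiaghayi and JafariRaviz \cite{HajiaghayiJ26} obtain time $n^{O(\log n/(\log\log n)^{1/6})}$. Larger savings have been announced for quasigroups \cite{Quasigroups26} and strongly regular graphs \cite{SRG26}.

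More is known about restricted classes of tournaments. Ponomarenko \cite{Ponomarenko11} gave a polynomial-time test for schurian tournaments. Arvind, Ponomarenko and Ryabov \cite{ArvindPR25} handled edge-colored tournaments that are spanned by a color of small degree. Building on their work, Grohe and Neuen \cite{GroheN26} solved TI in time $k^{O(\log k)}n^{O(1)}$ for twin width at most $k$. Since then, Ra{\ss}mann and Schweitzer \cite{RassmannS26} have obtained time $n^{O(d\log d)}$ for VC dimension $d$, and Neuen \cite{Neuen26} has obtained time $2^{2^{O(h^2)}}n^{O(1)}$ for tournaments that exclude a fixed $h$-vertex subtournament. These two results cover larger classes, but they do not improve the dependence on the twin width. The best dependence we are aware of is $k^{O(\log k/(\log\log k)^{1/6})}$, which results from using \cite{HajiaghayiJ26} as a subroutine in \cite{GroheN26}. We lower this exponent to $O(\sqrt{\log k})$.

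\begin{theorem}\label{thm:tww}
There is a deterministic isomorphism test for tournaments of twin width at most $k$ with running time $k^{O(\sqrt{\log k})}\cdot n^{O(1)}$.
\end{theorem}

In particular, TI is in polynomial time for twin width up to $2^{O((\log n)^{2/3})}$, where \cite{GroheN26} reaches $2^{O((\log n)^{1/2})}$. Every tournament has twin width less than $n$, so Theorem~\ref{thm:tww} requires a faster algorithm for all tournaments. This algorithm is the substance of the paper.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given tournaments $T_1$ and $T_2$ with $n$ vertices, computes $\Iso(T_1,T_2)$ in time $n^{O(\sqrt{\log n})}$.
\end{theorem}

To our knowledge, this is the first bound for TI of the form $n^{O((\log n)^{c})}$ with $c<1$. We do not settle whether TI is in polynomial time.

The algorithm individualizes each set of $O(\sqrt{\log n})$ vertices in turn and runs Weisfeiler-Leman refinement. Whenever a class falls into at most $n^{0.99}$ blocks, it also separates these blocks. The separation is paid for by recursive calls, which confine the possible permutations of the blocks to a solvable group. We prove that for a primitive input, some choice of the individualized set separates all vertices.

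The proof is by contradiction. If no choice works, then the relation ``$x$ is separated once $B$ is individualized'' defines a matroid. No relation between independent vertices can have density below $2^{-c\sqrt{\log n}}$, since repeated use of it would produce a small class. On the other hand, we can decrease such a density by a constant factor again and again, at the cost of constantly many vertices each time. If the matroid is trivial, this follows from the fact that all classes have odd size. If it is not, a failure to decrease the densities yields two vertices whose edge cannot be oriented.

Several tools are taken from earlier work. Splitting small classes during refinement, while tracking their permutations by hypergraph isomorphism, follows Neuen \cite{Neuen22}. Majority tournaments on blocks appear in \cite{GroheN26,Schweitzer17}. Eigenspaces of small dimension are used for TI in \cite{Neuen26}, following Evdokimov and Ponomarenko. We replace the packing argument given there by spaces of polynomials, in the spirit of \cite{DelsarteGS77}, and by a weak form of Macaulay's bound on Hilbert functions \cite{Macaulay27}. Our notions of closure and independence, as well as Lemma~\ref{lem:independence}, are modeled on algebraic closure, strong types and the independence theorem in model theory (see \cite{CherlinH03}). Finally, Ivanyos, Karpinski and Saxena \cite{IvanyosKS09} used antisymmetry to beat repeated halving, by a constant factor, in the related setting of polynomial factoring.

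Section~\ref{sec:prelim} collects the results we cite. Section~\ref{sec:stable} states the structure theorem and begins its proof, which is completed in Sections~\ref{sec:quasi} and~\ref{sec:triangles}. Section~\ref{sec:alg} contains the algorithm.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and Tournaments}

Logarithms have base $2$. We write $\one$ for the all-ones vector and $J$ for the all-ones matrix. For a binary relation $S$, let $S(u)=\{v\mid(u,v)\in S\}$, and let $S^\top$ be its transpose. Connectivity and components of digraphs refer to the underlying undirected graph.

Let $T$ be a tournament on a set $V$. We write $x\to y$ if $(x,y)$ is an edge. If all out-degrees are equal, then $T$ is \emph{regular} and $|V|$ is odd. We make $V^2$ a tournament lexicographically: $(x,y)\to(x',y')$ if $x\to x'$, or if $x=x'$ and $y\to y'$. Two disjoint sets of odd size are joined by an odd number of edges. So every family of disjoint sets of odd size carries a \emph{majority tournament}, in which $X\to Y$ if most edges between $X$ and $Y$ start in $X$.

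\subsection{Twin Width}

Call two disjoint vertex sets \emph{mixed} if there are edges between them in both directions. The \emph{twin width} $\tww(T)$ is the least $k$ with the following property. One can pass from the partition into singletons to the partition $\{V\}$, merging two parts at a time, so that no part is ever mixed with more than $k$ others. We use twin width only through the next result.

\begin{theorem}[Grohe and Neuen {\cite[Section 4]{GroheN26}}]\label{thm:gn}
There is an algorithm that, given tournaments $T_1,T_2$ and $k\ge1$, computes $\Iso(T_1,T_2)$ or reports that $\tww(T_1)>k$. It runs in time $n^{O(1)}$, apart from $n^{O(1)}$ computations of the isomorphism set of two vertex-colored tournaments with at most $2k+1$ vertices.
\end{theorem}

In \cite{GroheN26} these computations occur in the first claim in the proof of Lemma~4.1, where they are handed to the Babai-Luks algorithm. As noted there, all other steps take polynomial time.

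\subsection{Group Theory}

A \emph{solvable coset} from $\Omega_1$ to $\Omega_2$ is a set of bijections that is either empty or of the form $\Gamma\theta$, where $\Gamma$ is a solvable permutation group on $\Omega_1$ and $\theta\colon\Omega_1\to\Omega_2$ is a bijection. It is represented by $\theta$ and polynomially many generators of $\Gamma$; see \cite{Seress03} for the basic algorithms. The set $\Iso(T_1,T_2)$ of isomorphisms between two tournaments is a solvable coset by \cite{FeitT63}. Direct products of solvable cosets are solvable cosets.

\begin{theorem}[{\cite[Corollary 3.6]{BabaiL83}} and \cite{Miller83}]\label{thm:solvable}
Let $X_1,X_2$ be two colored digraphs or two hypergraphs, and let $\Lambda$ be a solvable coset between their vertex sets. Then the solvable coset $\Lambda\cap\Iso(X_1,X_2)$ can be computed in polynomial time.
\end{theorem}

We also need the usual wreath product construction.

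\begin{lemma}\label{lem:wreath}
Let $\Lambda$ be a solvable coset from $\Omega_1$ to $\Omega_2$. Suppose we are given disjoint, possibly empty tournaments $H_\omega$ for $\omega\in\Omega_1\uplus\Omega_2$, together with all sets $\Iso(H_\omega,H_{\omega'})$. Consider the bijections
\[\bigcup_{\omega\in\Omega_1}V(H_\omega)\longrightarrow\bigcup_{\omega\in\Omega_2}V(H_\omega)\]
that, for some $\gamma\in\Lambda$, map every $H_\omega$ isomorphically onto $H_{\gamma(\omega)}$. They form a solvable coset, which can be computed in polynomial time.
\end{lemma}

\begin{proof}
Color each $\omega$ by the isomorphism type of $H_\omega$, and compute the color-preserving part of $\Lambda$ by Theorem~\ref{thm:solvable}. If it is empty, so is the answer. Otherwise write it as $\Gamma\theta$. Lift $\theta$ and the generators of $\Gamma$ using the given isomorphisms, and add generators of $\Aut(H_\omega)$ for all $\omega\in\Omega_1$. The resulting group has the normal subgroup $\prod_\omega\Aut(H_\omega)$, and the quotient is a homomorphic image of $\Gamma$. So it is solvable.
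\end{proof}

\section{Stable Families}\label{sec:stable}

Let $T$ be a tournament on a set $V$ of $n$ vertices. We fix the parameters
\[F=n^{0.01},\qquad t=n^{0.99},\qquad s=n^{0.05},\qquad D=\tfrac1{20}\sqrt{\log n},\qquad K=\lceil200D\rceil.\]
Throughout, $n$ exceeds a sufficiently large absolute constant $n_0$. Numerical estimates use without comment that $D\to\infty$ and $2^D=n^{o(1)}$.

A \emph{base} is a set $B\subseteq V$ with $|B|\le K$. For a tuple $\bar c$, we write $B\bar c$ for the union of $B$ and the entries of $\bar c$, and likewise for a set in place of $\bar c$. Let $V^{\le8}$ be the set of tuples of length $1,\dots,8$. We consider one equivalence relation $\sim_B$ on $V^{\le8}$ for each base $B$. Its classes are the \emph{$B$-classes}, and $[\bar u]_B$ is the class of $\bar u$.

\begin{definition}
The family $(\sim_B)$ is \emph{stable} if the following holds for every base $B$.
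\begin{enumerate}[label=(S\arabic*)]
\item Tuples in the same $B$-class have the same length and the same pattern of equalities and edges. Each element of $B$ forms a class of its own.
\item Let $\bar u\sim_B\bar v$ have length $\ell$. Then $\bar u\circ\pi\sim_B\bar v\circ\pi$ for all $\ell'\le8$ and all maps $\pi\colon[\ell']\to[\ell]$. If $\ell<8$, then $|\{x\mid\bar ux\in C\}|=|\{x\mid\bar vx\in C\}|$ for every $B$-class $C$.
\item If $B'\subseteq B$, then $\sim_B$ refines $\sim_{B'}$.
\item If $|B|\le K-4$, then $\{(\bar c,u,v)\in V^4\times V^2\times V^2\mid u\sim_{B\bar c}v\}$ is a union of $B$-classes.
\item If $P\subseteq V^2$ and $S\subseteq P\times P$ are $B$-classes, then the digraph $(P,S)$ is connected or has more than $t$ components.
\end{enumerate}
The \emph{closure} of $B$ is $\cl(B)=\{x\in V\mid[x]_B=\{x\}\}$. The family is \emph{primitive} if $V$ is an $\emptyset$-class and every $\emptyset$-class of pairs of distinct vertices has out-degree greater than $t$.
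\end{definition}

Conditions (S1)--(S4) are enforced by combinatorial refinement. Condition (S5) is the one that costs recursive calls. We can now state the structure theorem.

\begin{theorem}\label{thm:structure}
If $n>n_0$, then every primitive stable family has a base $B$ with $\cl(B)=V$.
\end{theorem}

\subsection{Definability}

Fix a stable family. By (S1) and (S2), we may identify a vertex $x$ with the pair $(x,x)$, so everything we say about pairs applies to vertices. A function on $V^\ell$ is \emph{$B$-definable} if it is constant on $B$-classes. A set is $B$-definable if its indicator function is. The following consequences of (S1)--(S4) are used throughout.

\begin{itemize}
\item Definability is preserved by pointwise operations, by permuting, identifying and adding variables, and by summing over a variable, as long as at most eight vertex variables occur. It is also preserved by enlarging $B$.
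\item If $\bar u\sim_B\bar v$ have length less than $8$, then for every $x$ there is a $y$ with $\bar ux\sim_B\bar vy$. If $x\in\cl(B)$, then $y=x$. So substituting an element of $\cl(B)$ for a variable preserves $B$-definability. Also, a pair forms a class of its own exactly if it lies in $\cl(B)^2$.
\item For a $B$-class $P\subseteq V^2$, the $B$-definable real $P\times P$ matrices form an algebra. It contains $I$ and $J$ and is closed under transposition and entrywise products. Its members have constant diagonal and constant row and column sums. The orthogonal projection onto an eigenspace, or onto the column space, of a symmetric member is a polynomial in that member and hence definable. Distances in a definable graph on $P$ are definable.
\item If $|B|\le K-4$ and $\bar c$ has length at most $4$, then $|[u]_{B\bar c}|$ is a $B$-definable function of $(\bar c,u)$. In particular, the relation $x\in\cl(B\bar c)$ is $B$-definable.
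\end{itemize}

\begin{lemma}\label{lem:odd}
Every $B$-class $P\subseteq V^2$ has odd size, and either $|P|=1$ or $|P|>t$. In particular, every $B$-definable set of at most $t$ vertices is contained in $\cl(B)$.
\end{lemma}

\begin{proof}
By (S1) and (S2), the lexicographic tournament on $P$ is regular. For the second statement, apply (S5) to the class $\{(u,u)\mid u\in P\}$.
\end{proof}

\subsection{Closure and Rank}

\emph{From here to the end of Section~\ref{sec:triangles}, we assume that the family is primitive and that $\cl(B)\ne V$ for every base $B$.} Our goal is a contradiction. We first show that closures are very small.

\begin{lemma}\label{lem:closure}
For every base $B$ we have $|\cl(B)|<s$.
\end{lemma}

\begin{proof}
Let $A$ be the skew-symmetric matrix with $A_{xy}=1$ if $x\to y$. Since $V$ is an $\emptyset$-class, $T$ is regular, $n$ is odd and $A\one=0$. Modulo $2$, a principal submatrix of $A$ of order $n-1$ equals $J-I$, whose square is $I$. So the kernel of $A$ is spanned by $\one$. Choose a polynomial $g$ with $g(\xi)=\xi^{-1/2}$ for each nonzero eigenvalue $\xi$ of $A^\top A$, and let $U=A\,g(A^\top A)$. This matrix is $\emptyset$-definable and skew-symmetric, and $U^\top U=I-J/n$.

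Let $Y=\cl(B)$ and $Z=V\setminus Y$. By Lemma~\ref{lem:odd}, $|Z|>t$ and $Z$ is a union of fewer than $F$ $B$-classes. In the $Y\times Z$ submatrix of $U$, columns from the same class are equal. So this submatrix has rank at most $F$ and operator norm at most $1$, which gives
\begin{equation}\label{eq:cut}
\sum_{y\in Y,\,z\in Z}U_{yz}^2\le F.
\end{equation}

By primitivity, there are fewer than $F$ non-diagonal $\emptyset$-classes of pairs. The diagonal of $U$ is zero, and the squares in each row sum to $1-1/n$. So there is such a class $S$, of out-degree $d$ say, on which $U_{xy}^2\ge1/(2Fd)$. The undirected graph $G=S\cup S^\top$ is $2d$-regular. It has fewer than $F$ components and is therefore connected by (S5). Its diameter is less than $F$, because distance is definable.

Let $\mu$ be the largest eigenvalue on $\one^\perp$ of the normalized adjacency matrix of $G$. Scale the columns of the projection onto its eigenspace to unit vectors $w_x$. The inner product $\langle w_x,w_y\rangle$ is the same on all edges, so it equals $\mu$ there. As $\sum_xw_x=0$, two of the vectors are at distance at least $\sqrt2$. Hence $\sqrt2\le F\sqrt{2(1-\mu)}$, that is, $1-\mu\ge F^{-2}$. The number of edges of $G$ between $Y$ and $Z$ is at least $2d(1-\mu)|Y||Z|/n$. With \eqref{eq:cut} we obtain $|Y||Z|\le F^4n$, and so $|Y|<F^5=s$.
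\end{proof}

In the rest of the proof, all sets used as bases have at most $160D\le K-4$ elements, so that (S4) applies to them.

\begin{lemma}\label{lem:matroid}
For all vertices $x,y$ the following holds.
\begin{enumerate}
\item If $y\in\cl(B)$, then $\cl(By)=\cl(B)$.
\item If $x\in\cl(By)\setminus\cl(B)$, then $y\in\cl(Bx)$.
\item $\cl(\emptyset)=\emptyset$ and $\cl(\{y\})=\{y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the set $\cl(By)$ is $B$-definable and has at most $t$ elements, so Lemma~\ref{lem:odd} applies. In (b), let $C=[x,y]_B$. All $(x',y')\in C$ satisfy $x'\in\cl(By')$, so $|C|\le ns$. Since $|[x]_B|>t$, we get $|C(x)|\le ns/t\le t$. The set $C(x)$ is $Bx$-definable and contains $y$, so $y\in\cl(Bx)$. In (c), the relation $x\in\cl(\{y\})$ is $\emptyset$-definable and has degree less than $t$. By primitivity it contains no pair of distinct vertices.
\end{proof}

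Thus $\cl$ induces a matroid on every set of at most $160D$ vertices. Let $\rk_B(\bar u)$ be the rank of $B\bar u$ minus the rank of $B$. For tuples of length at most $4$, this is a $B$-definable function. Vertices $x_1,\dots,x_r$ are \emph{independent over $B$} if they have rank $r$ over $B$. Two pairs $u,v$ are \emph{independent over $B$} if $\rk_B(u)=\rk_B(v)=1$ and $\rk_B(uv)=2$.

A \emph{rank-one class over $B$} is a $B$-class of pairs $u$ with $\rk_B(u)=1$. For rank-one classes $P,Q$, a $B$-class $S\subseteq P\times Q$ is \emph{free} if $u$ and $v$ are independent for $(u,v)\in S$.

\begin{lemma}\label{lem:rankone}
Let $P,Q$ be rank-one classes over $B$.
\begin{enumerate}
\item We have $t<|P|\le ns$. Every $u\in P$ is independent of all but at most $s^2$ elements of $Q$.
\item A free class $S\subseteq P\times Q$ has in- and out-degree greater than $t$. If $P=Q$, then $(P,S)$ is connected.
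\end{enumerate}
\end{lemma}

\begin{proof}
Throughout $P$, one fixed entry lies in the closure of $B$ and the other entry. This gives $|P|\le ns$, and Lemma~\ref{lem:odd} gives $|P|>t$. An element of $Q$ that is not independent of $u$ lies in $\cl(Bu)^2$. This proves (a). For (b), the set $S(u)$ is $Bu$-definable and not contained in $\cl(Bu)^2$. So it has more than $t$ elements, and likewise for $S^\top$. If $P=Q$, there are at most $ns/t\le t$ components, and (S5) applies.
\end{proof}

\section{Quasirandomness}\label{sec:quasi}

Let $P$ be a rank-one class over $B$. For a $B$-class $S\subseteq P\times P$, let $M_S$ be its adjacency matrix divided by its degree. This matrix is doubly stochastic. For a pair $u$ and a vertex $y$ that are independent over $B$, we define
\[\lambda_B(P)=\max_{S\subseteq P\times P\text{ free}}\big\|M_S|_{\one^\perp}\big\|,\qquad\rho_B(u,y)=\frac{|[u]_{By}|}{|[u]_B|},\]
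where $\|\cdot\|$ is the operator norm. The main result of this section bounds both quantities.

\begin{proposition}\label{prop:quasi}
Suppose that $|B|\le50D$.
\begin{enumerate}
\item Every rank-one class $P$ over $B$ satisfies $\lambda_B(P)\le2^{-5D}$.
\item If the pair $u$ and the vertex $y$ are independent over $B$, then $\rho_B(u,y)\ge2^{-D}$.
\end{enumerate}
\end{proposition}

We show that a violation of either bound allows us to shrink every large subclass of $P$, or of $[u]_B$, by a factor $2^{D/2}$. After $O(D)$ such steps the class is too small. We begin with two simple properties of $\lambda_B$.

\begin{lemma}\label{lem:linalg}
Let $P$ be a rank-one class over $B$, let $\lambda=\lambda_B(P)$, and let $M$ be a $B$-definable $P\times P$ matrix.
\begin{enumerate}
\item If $M$ is positive semidefinite and $M\one=0$, then $M(u,v)\le\lambda M(u,u)$ for all independent $u,v$.
\item Suppose $M$ is stochastic, and a step of $M$ from a uniformly random $u$ leads to an element not independent of $u$ with probability $\vartheta$. Then $\|M|_{\one^\perp}\|\le\lambda+\vartheta$.
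\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $S=[u,v]_B$. Expanding $M$ in an orthonormal eigenbasis gives $|P|\,M(u,v)=\tr(M_S^\top M)\le\lambda\tr M=\lambda|P|\,M(u,u)$. In (b), $M$ is a convex combination of the matrices $M_S$. The classes that are not free have total weight $\vartheta$, and $\|M_S\|\le1$ for all $S$.
\end{proof}

\subsection{Large Eigenvalues}

For a space $W$ of real functions on a finite set, let $W^j$ be the span of all products of $j$ members of $W$. The next lemma is the weak form of Macaulay's bound \cite{Macaulay27} that we need.

\begin{lemma}\label{lem:hilbert}
Let $m=\dim W\ge1$ and $h_j=\dim W^j$. For all $j\ge1$ and all real $L\ge1$,
\[h_{2j}\le h_j^2/L+3mL^{2\log(4m)}.\]
\end{lemma}

\begin{proof}
Fix a basis of $W$ and order the monomials of each degree in this basis lexicographically. Call a monomial \emph{standard} if, as a function, it is not in the span of the smaller monomials of the same degree. There are $h_j$ standard monomials of degree $j$. Divisors of standard monomials are standard, because the order is compatible with multiplication.

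Consider a monomial of degree $2j$ with sorted exponents $e_1\ge\dots\ge e_m$. Define its weight as $\omega=\prod_{i\ge2}(e_i+1)$, and put $e_{m+1}=0$. For odd $i\le m$, round $(e_i+e_{i+1})/2$ up or down to an integer $g_i$, in such a way that the $g_i$ sum to $j$. Then $e_{i+1}\le g_i\le e_i$. So every choice of integers $0\le d_{i+1}\le e_{i+1}$, together with $d_i=g_i-d_{i+1}$, gives the exponents of a divisor of degree $j$. There are $\prod_{i\text{ even}}(e_i+1)\ge\sqrt\omega$ choices. Hence a standard monomial of degree $2j$ and weight above $L^2$ is the product of at least $L$ ordered pairs of standard monomials of degree $j$. There are at most $h_j^2/L$ such monomials.

Now let $q=\log(4m)$, so that $\sum_{r\ge2}r^{-q}\le\frac1m\sum_{r\ge2}r^{-2}\le\frac1m$. A monomial of degree $2j$ is determined by a variable of largest exponent and the exponents of the other variables. So the sum of $\omega^{-q}$ over all these monomials is at most $m(1+1/m)^{m-1}\le3m$. At most $3mL^{2q}$ of them have weight at most $L^2$.
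\end{proof}

\begin{lemma}\label{lem:sparse}
Let $P$ be a rank-one class over $B$ with $\lambda_B(P)\ge2^{-11D}$. Then some free class in $P\times P$ has degree less than $2^{-D}|P|$.
\end{lemma}

\begin{proof}
Suppose all free classes have degree at least $2^{-D}|P|$. Let $S$ attain $\lambda=\lambda_B(P)$. Since $\tr(M_S^\top M_S)\le2^D$, the $\lambda^2$-eigenspace of $M_S^\top M_S$ in $\one^\perp$ has dimension at most $2^{23D}$. Let $W$ be the sum of this eigenspace and the constant functions. Then $2\le m=\dim W\le2^{23D+1}$, and the projection $\Pi$ onto $W$ is definable. The space $W^j$ is the column space of the $j$-th entrywise power of $\Pi$. So the projection $\Pi_j$ onto $W^j$ is definable as well.

Let $h_j=\dim W^j$ and $k_j=|P|\,\Pi_j$. Fix $u\in P$, and let $v\in P$ be uniformly random. Then
\[k_j(u,u)=h_j,\qquad\EE_v\,k_j(u,v)^2=h_j,\qquad|k_j(u,v)|\le h_j.\]
If $v$ is independent of $u$, the value $k_j(u,v)$ is taken on at least a $2^{-D}$ fraction of $P$. Hence $k_j(u,v)^2\le2^Dh_j$ for these $v$. The function $g(v)=k_j(u,v)^2$ lies in $W^{2j}$, so $g(u)=\EE_v\,k_{2j}(u,v)g(v)$. By Cauchy-Schwarz,
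\[h_j^4=g(u)^2\le h_{2j}\,\EE_v\,g(v)^2\le h_{2j}\big(2^Dh_j^2+h_j^4s^2/t\big).\]
Assume that $h_j\le n^{1/4}$. Then $h_{2j}\le h_j^2\le t/(2s^2)$, and we obtain $h_j^2\le2^{D+1}h_{2j}$. Lemma~\ref{lem:hilbert} with $L=2^{D+2}$ now yields
\[h_j^2\le3mL^{1+2\log(4m)}\le2^{46D^2+O(D)}\le2^{50D^2}=n^{1/8}.\]
We have $h_1=m\le n^{1/16}$ and $h_{j+1}\le mh_j$. So by induction $h_j\le n^{1/16}$ for all $j$.

Write $u\equiv v$ if all functions in $W$ agree on $u$ and $v$. This relation is definable, being equivalent to $\Pi(u,v)=\Pi(u,u)$. For large $j$, the space $W^j$ consists of all functions that are constant on the $\equiv$-classes. So there are at most $n^{1/16}$ such classes, and one of them has more than $s^2$ elements. By Lemma~\ref{lem:rankone}, $\equiv$ contains a free class, and this class is connected. Thus all functions in $W$ are constant, contradicting $m\ge2$.
\end{proof}

To apply Lemma~\ref{lem:sparse} repeatedly, we show that all large subclasses inherit a large eigenvalue. It is important that the loss does not depend on the number of vertices added to the base.

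\begin{lemma}\label{lem:hereditary}
Let $B\subseteq B'$. Let $P$ be a rank-one class over $B$, and let $Z\subseteq P$ be a rank-one class over $B'$. Then $\lambda_{B'}(Z)\ge\lambda_B(P)^2/5-n^{-1/2}$.
\end{lemma}

\begin{proof}
Let $S$ attain $\lambda=\lambda_B(P)$, which we may assume to be positive. Scale the columns of the projection onto the $\lambda^2$-eigenspace of $M_SM_S^\top$ in $\one^\perp$ to unit vectors $w_u$, $u\in P$. They sum to zero. Let $p_v$ be the mean of $w_u$ over $u\in S^\top(v)$. Then the mean of $p_v$ over $v\in S(u)$ is $\lambda^2w_u$. The function $\langle w_u,p_v\rangle$ is $B$-definable, so it equals $\lambda^2$ on $S$. It follows that $\|p_v\|^2=\lambda^2$.

Choose $u\in Z$ and then $v\in S(u)$ uniformly at random. Put $\bar w=\EE\,w_u$ and
\[\delta=\EE\|w_u-\bar w\|^2=1-\|\bar w\|^2.\]
At least half of all $(u,u')\in Z^2$ are independent over $B$, and they satisfy $\langle w_u,w_{u'}\rangle\le\lambda$ by Lemma~\ref{lem:linalg}(a). Hence $\delta\ge(1-\lambda)/2$. Also $\delta>0$. Otherwise the $B$-definable relation $w_u=w_{u'}$ would contain a free class, and by connectivity all $w_u$ would be equal. Direct calculation gives
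\[\EE\langle w_u-\bar w,\,p_v-\lambda^2\bar w\rangle=\lambda^2\delta,\qquad\EE\|p_v-\lambda^2\bar w\|^2=\lambda^2(1-\lambda^2+\lambda^2\delta)\le5\lambda^2\delta.\]
Now choose $u'$ uniformly from $Z\cap S^\top(v)$. Given $v$, the variables $u$ and $u'$ are independent and identically distributed. By Cauchy-Schwarz,
\begin{equation}\label{eq:corr}
\EE\langle w_u-\bar w,\,w_{u'}-\bar w\rangle=\EE\big\|\EE[w_u-\bar w\mid v]\big\|^2\ge\lambda^2\delta/5.
\end{equation}
The transition matrix from $u$ to $u'$ is $B'$-definable. If $d>t$ is the degree of $S$, then each $v\in P$ contributes at most $s^2/(|Z|d)$ to the probability that $u$ and $u'$ are not independent over $B'$. So this probability is at most $ns^3/t^2\le n^{-1/2}$. Applying Lemma~\ref{lem:linalg}(b) to each coordinate bounds the left side of \eqref{eq:corr} by $(\lambda_{B'}(Z)+n^{-1/2})\delta$.
\end{proof}

\subsection{Densities}

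\begin{lemma}\label{lem:sampling}
Let the pair $u$ and the vertex $y$ be independent over $B$. Put $P=[u]_B$, $R=[u,y]_B$, $\rho=\rho_B(u,y)$ and $\lambda=\lambda_B(P)$.
\begin{enumerate}
\item Let $u',u''\in P$ be independent over $B$. For uniformly random $y'\in R(u')$, the probability that $u''\sim_{By'}u'$ is at most $\rho+\lambda$.
\item Let $f\colon P\to\mathbb R$ have mean zero. For $(u',y')\in R$, let $\bar f(u',y')$ be the mean of $f$ on $[u']_{By'}$. Then $\EE_R\,\bar f^2\le(\lambda+s^2/t)\,\EE_P\,f^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes $[u']_{By'}$ with $(u',y')\in R$ all have size $\rho|P|>t$. For fixed $y'$ they partition $R^\top(y')$. Consider the random step that starts at $u'$, chooses $y'\in R(u')$, and moves to a uniformly random element of $[u']_{By'}$. Its transition matrix $N$ is $B$-definable and symmetric. It satisfies $\EE_P(f\cdot Nf)=\EE_R\,\bar f^2$ for every $f$, so it is positive semidefinite. Part (b) now follows from Lemma~\ref{lem:linalg}(b). The probability in (a) equals $\rho|P|\,N(u',u'')$, and $N(u',u')=1/(\rho|P|)$. So (a) follows from Lemma~\ref{lem:linalg}(a), applied to $N-J/|P|$.
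\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
Call a rank-one class $P$ over $B$ \emph{shrinkable} if the following holds. For every $B'\supseteq B$ with $|B'|\le150D$ and every rank-one class $Z\subseteq P$ over $B'$, there are a pair $v$ and a rank-one class $Z'\subseteq Z$ over $B'v$ with $|Z'|\le2^{-D/2}|Z|$. No class is shrinkable. Indeed, $\lceil48D\rceil$ shrinking steps would use bases of size at most $146D+2$. They would produce a rank-one class of size at most $ns\,2^{-24D^2}=t$, contrary to Lemma~\ref{lem:rankone}.

Suppose (a) fails for $P$, and let $B'$ and $Z$ be as above. Lemma~\ref{lem:hereditary} gives $\lambda_{B'}(Z)\ge2^{-11D}$. By Lemma~\ref{lem:sparse}, some free $B'$-class $S\subseteq Z\times Z$ has degree less than $2^{-D}|Z|$. For $(v,u)\in S$, the class $[u]_{B'v}$ has rank one and is contained in $S(v)$. So $P$ is shrinkable, a contradiction.

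Suppose (b) fails for $u$ and $y$. We use the notation of Lemma~\ref{lem:sampling}, and again let $B'$ and $Z$ be as above. Fix $u'\in Z$ and choose $y'\in R(u')$ uniformly. By (a) and Lemma~\ref{lem:sampling}(a),
\[\EE\,\big|[u']_{By'}\cap Z\big|\le(\rho+\lambda)|Z|+s^2\le3\cdot2^{-D}|Z|.\]
Moreover, $y'\in\cl(B'u')$ has probability at most $s/t$. By Markov's inequality, some $y'\notin\cl(B'u')$ satisfies $|[u']_{By'}\cap Z|\le2^{-D/2}|Z|$. The class $[u']_{B'y'}$ has rank one and lies in this intersection. So $P$ is shrinkable, again a contradiction.
\end{proof}

As a consequence, independent vertices cut a class in an almost independent way.

\begin{lemma}\label{lem:independence}
Let $|B|\le50D$. Let $P$ be a rank-one class over $B$, and let $y,z$ be vertices that are independent over $B$. Let $Y\subseteq P$ and $Z\subseteq P$ be rank-one classes over $By$ and $Bz$, respectively. Then
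\[s^2<|Y\cap Z|\le1.01\,\frac{|Y||Z|}{|P|}.\]
\end{lemma}

\begin{proof}
Choose $u\in Y$ and put $R=[u,y]_B$. Let $\beta=|Z|/|P|$, let $f$ be the indicator function of $Z$ minus $\beta$, and let $\gamma$ be the mean of $f$ on $Y$. The function $\bar f$ from Lemma~\ref{lem:sampling} is $Bz$-definable. So for every $y'\in[y]_{Bz}$, the set $R^\top(y')$ contains a $By'$-class of size $|Y|$ on which $f$ has mean $\gamma$.

By Proposition~\ref{prop:quasi}(b), the ratios $|[y]_{Bz}|/|[y]_B|$, $|Y|/|P|$ and $\beta$ are all at least $2^{-D}$. Thus $\bar f=\gamma$ on at least a $2^{-2D}$ fraction of $R$. Lemma~\ref{lem:sampling}(b) and Proposition~\ref{prop:quasi}(a) give $2^{-2D}\gamma^2\le2^{1-5D}\beta$. Hence $(\gamma/\beta)^2\le2^{1-2D}\le10^{-4}$. Since $|Y\cap Z|=(\beta+\gamma)|Y|$ and $|Y|>t$, both inequalities follow.
\end{proof}

\section{Parity and Triangles}\label{sec:triangles}

We now use the orientation of $T$ to contradict Proposition~\ref{prop:quasi}(b). A \emph{triangle over $B$} is a triple $(x,a,b)$ of vertices that are pairwise independent over $B$ and satisfy $\rk_B(x,a,b)=2$. So each of the three lies in the closure of $B$ and the other two. A parity argument shows that triangles exist.

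\begin{lemma}\label{lem:triangle}
There is a triangle over some base of size at most $3D$.
\end{lemma}

\begin{proof}
Suppose not. Then $\cl(B)=B$ whenever $|B|\le3D$. Indeed, a minimal counterexample $B$ has two distinct elements $a,b$ by Lemma~\ref{lem:matroid}(c). Any $x\in\cl(B)\setminus B$ then gives a triangle $(x,a,b)$ over $B\setminus\{a,b\}$.

We show that for every $i\le\lceil2D\rceil$ there are a base $B$ of size $i$ and distinct vertices $x,y\notin B$ with $\rho_B(x,y)\le\frac12\cdot0.6^i$. For $i=\lceil2D\rceil$ this contradicts Proposition~\ref{prop:quasi}(b). For $i=0$ any distinct $x,y$ will do, because $[x]_{\{y\}}$ is contained in the in- or out-neighborhood of $y$.

Suppose $B,x,y$ have been found for $i$. Let $P=[x]_B$ and $Y=[x]_{By}$, and choose $a\in P\setminus(Y\cup\{y\})$. All classes have odd size. So $P\setminus\{a\}$ is the union of an even number of $Ba$-classes. Since $|Y|$ is odd, one of these classes $Z$ meets $Y$ in an even number of vertices. By Lemma~\ref{lem:independence}, $Y\cap Z$ is nonempty and has size at most $1.01\rho_B(x,y)|Z|$. Being of even size, it consists of at least two $Bay$-classes. Let $x'$ lie in a smallest one. Then $x'\notin Bay$ and $\rho_{Ba}(x',y)\le0.6\rho_B(x,y)$.
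\end{proof}

Once triangles are present, this argument stops working, because an even intersection may consist of one large class and some vertices of the closure. We therefore study pairs whose density cannot be decreased any further.

Let $x,y$ be vertices that are independent over $B$. The pair $(x,y)$ is \emph{settled over $B$} if
\[\rho_{Bz'}(x',y')>0.6\,\rho_B(x,y)\]
whenever $(x',y')\sim_B(x,y)$ and $x',y',z'$ are independent over $B$. This property depends only on $[x,y]_B$. For vertices $x,a,b$ that are pairwise independent over $B$, we put
\[C_B(x;a,b)=\big([x]_{Ba}\cap[x]_{Bb}\big)\setminus\cl(Bab).\]

\begin{lemma}\label{lem:cell}
Let $|B|\le50D$, and let $x,a,b$ be pairwise independent over $B$. If $(x,b)$ is settled over $B$, then $C_B(x;a,b)$ is a single $Bab$-class.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:independence}, the set is a nonempty union of $Bab$-classes, of total size at most $1.01\rho_B(x,b)\,|[x]_{Ba}|$. If $x'$ belongs to it, then $(x',b)\sim_B(x,b)$, and $x',a,b$ are independent. Hence $|[x']_{Bab}|>0.6\rho_B(x,b)\,|[x]_{Ba}|$. There is no room for two such classes.
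\end{proof}

\begin{lemma}\label{lem:configuration}
There are a base $B$ with $|B|\le27D$ and triangles $(x,a_i,b_i)$ over $B$, for $i\in[3]$, with the following properties. Here $X$ denotes the set of these seven vertices.
\begin{enumerate}
\item The vertices $x,a_1,a_2,a_3$ are independent over $B$.
\item The six pairs $(x,b_i)$ and $(b_i,b_j)$, $i<j$, are settled over $B$. They are also settled over $Bz$ for every $z\notin\cl(BX)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the base $B$ and the triangle $(x,a_1,b_1)$ from Lemma~\ref{lem:triangle}. The class $[a_1]_{Bx}$ has more than $t$ elements. So it contains $a_2,a_3$ such that (a) holds. Choose $b_i$ with $(x,a_i,b_i)\sim_B(x,a_1,b_1)$ for $i=2,3$. Then $x,b_1,b_2,b_3$ are independent as well.

A \emph{step} adds to the current base $B$ a vertex $z\notin\cl(BX)$. It changes no rank of a subset of $X$. Let $\Phi(B)$ be the sum of $\log(1/\rho_B(p,q))$ over the six pairs $(p,q)$. While $|B|\le50D$, we have $0\le\Phi(B)\le6D$ by Proposition~\ref{prop:quasi}. Since $[p]_{Bqz}\subseteq[p]_{Bq}\cap[p]_{Bz}$, Lemma~\ref{lem:independence} gives $\rho_{Bz}(p,q)\le1.01\rho_B(p,q)$. So a step decreases each summand by at most $\log1.01$.

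As long as one or two steps can increase $\Phi$ by at least $1/2$, perform them. This happens at most $12D$ times, and the final base $B$ has size at most $27D$.

Let $B'$ be either $B$ or $Bz$ with $z\notin\cl(BX)$. Suppose that one of the pairs $(p,q)$ is not settled over $B'$, as witnessed by $(p',q',z')$. The vertices $z''$ with $(p,q,z'')\sim_{B'}(p',q',z')$ form a nonempty $B'pq$-definable set disjoint from $\cl(B'pq)$. It has more than $t$ elements, so we can choose $z''\notin\cl(B'X)$ in it. By (S4), $\rho_{B'z''}(p,q)\le0.6\rho_{B'}(p,q)$. Therefore
\[\Phi(B'z'')\ge\Phi(B)+\log(1/0.6)-11\log1.01>\Phi(B)+1/2,\]
which contradicts the choice of $B$.
\end{proof}

We finish by giving each of the three triangles a sign and showing that no two signs agree.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take $B$ and $X$ from Lemma~\ref{lem:configuration}. Let $(x,a,b)$ be any triangle over $B$ such that $(x,b)$ is settled. Then $x\in\cl(Bab)$, and $C_B(x;a,b)$ is a $Bab$-class that does not contain $x$. So all edges between $x$ and $C_B(x;a,b)$ have the same direction. Call the triangle \emph{positive} if they leave $x$, and \emph{negative} otherwise. The relation $x'\in C_B(x;a,b)$ is $B$-definable in $(x',x,a,b)$. So the sign depends only on $[x,a,b]_B$.

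Let $i<j$, and write $(a,b)=(a_i,b_i)$ and $(c,d)=(a_j,b_j)$. We claim that $(x,a,b)$ and $(x,c,d)$ have opposite signs. This cannot hold for all three choices of $i<j$, so the claim proves the theorem.

Choose $z\in[x]_{Bb}\setminus\cl(BX)$ and put $B^*=Bza$. The pair $u=(x,b)$ has rank one over each of $B^*$, $B^*c$ and $B^*d$. The vertices $c,d$ are independent over $B^*$. By Lemma~\ref{lem:independence}, there is a pair
\[u'=(x',b')\in\big([u]_{B^*c}\cap[u]_{B^*d}\big)\setminus\cl(B^*cd)^2.\]
As $u'\sim_{B^*}u$, we have
\begin{equation}\label{eq:copy}
(z,x',a,b')\sim_B(z,x,a,b).
\end{equation}
In particular, $(x',a,b')$ is a triangle over $B$ with the same sign as $(x,a,b)$. If one of $x',b'$ were in $\cl(B^*cd)$, then so would be the other. Hence neither is, and
\begin{equation}\label{eq:first}
x'\in C_B(x;c,d).
\end{equation}

Next, $b,c,d$ are independent over $Bz$. So both $b$ and $b'$ lie in $C_{Bz}(b;c,d)$. The pair $(b,d)$ is settled over $Bz$, and Lemma~\ref{lem:cell} gives $b'\sim_{Bzcd}b$. Since $x,z\in\cl(Bzcd)$, it follows that
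\begin{equation}\label{eq:swap}
(z,x,b')\sim_B(z,x,b).
\end{equation}
We chose $z$ with $z\sim_{Bb}x$. Transferring this statement along \eqref{eq:copy} and \eqref{eq:swap} by (S4) gives $z\sim_{Bb'}x'$ and $z\sim_{Bb'}x$. So $x\sim_{Bb'}x'$. We also have $x\sim_{Ba}x'$, because $u\sim_{B^*}u'$. Finally, $x\notin\cl(Bab')$. Otherwise Lemma~\ref{lem:matroid} would give $b'\in\cl(Bax)\subseteq\cl(B^*cd)$. Altogether,
\begin{equation}\label{eq:second}
x\in C_B(x';a,b').
\end{equation}

By \eqref{eq:first}, the triangle $(x,c,d)$ is positive exactly if $x\to x'$. By \eqref{eq:second}, the triangle $(x',a,b')$, and hence $(x,a,b)$, is positive exactly if $x'\to x$. Since $x\ne x'$, exactly one of these edges is present. This proves the claim.
\end{proof}

\section{The Isomorphism Algorithm}\label{sec:alg}

We first compute stable families, together with solvable cosets that control the action of isomorphisms on their classes. Let $T_1,T_2$ be tournaments with $n>n_0$ vertices. A \emph{pointed tournament} is a pair $\fa=(T_i,\bar b)$, where $\bar b$ enumerates a base of $T_i$. Isomorphisms between pointed tournaments must map one tuple to the other, entry by entry.

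\begin{lemma}\label{lem:refine}
The following can be computed in time $n^{O(K)}$, apart from $n^{O(K)}$ computations of isomorphism sets of tournaments with at most $t$ vertices:
\begin{enumerate}
\item isomorphism-invariant stable families for $T_1$ and $T_2$;
\item for all pointed tournaments $\fa,\fa'$ with bases of equal size, a solvable coset $\Lambda_{\fa,\fa'}$ from $\CP_\fa$ to $\CP_{\fa'}$ that contains every bijection induced by an isomorphism $\fa\to\fa'$.
\end{enumerate}
Here $\CP_\fa$ denotes the set of classes over the base of $\fa$.
\end{lemma}

\begin{proof}
For both tournaments and every base $B$, we maintain a partition $\CP_B$ of $V^{\le8}$. Initially, a tuple is classified by its length, its pattern of equalities and edges, and by which entries equal which elements of $B$.

View a class $S\subseteq V^4$ as a digraph on the pairs that occur in it. Call $S$ \emph{narrow} if this digraph has at most $t$ components and all of them have odd size. One round refines all partitions simultaneously. The new class of $\bar u$ over $B$ is determined by the following data, all taken from the previous round:
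\begin{enumerate}[label=(R\arabic*)]
\item the class of $\bar u\circ\pi$ in $\CP_B$, for every map $\pi$ as in (S2);
\item if $\bar u$ has length less than $8$, the number $|\{x\mid\bar ux\in C\}|$ for every $C\in\CP_B$;
\item the class of $\bar u$ in $\CP_{B\setminus\{b\}}$, for every $b\in B$;
\item if $|B|\le K-4$ and $\bar u=(\bar c,u,v)\in V^4\times V^2\times V^2$, whether $u$ and $v$ lie in the same class of $\CP_{B\bar c}$;
\item if $\bar u$ is a pair, the component containing it (if any) of every narrow $S\in\CP_B$.
\end{enumerate}
There are $n^{O(K)}$ bases, so after $n^{O(K)}$ rounds nothing changes. Then (S1)--(S4) hold by construction. Let $P$ and $S$ be as in (S5). The components of $(P,S)$ have equal size, because connectivity is definable. This size divides $|P|$, which is odd by (S1) and (S2) alone, as in Lemma~\ref{lem:odd}. So if there are at most $t$ components, then $S$ is narrow. Since (R5) does not split $P$, there is only one component. Thus the families are stable. In every round, an isomorphism $\fa\to\fa'$ maps $\CP_\fa$ to $\CP_{\fa'}$.

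It remains to maintain the cosets. The initial classes have isomorphism-invariant names. We let $\Lambda_{\fa,\fa'}$ consist of the name-preserving bijection if there is one, and let it be empty otherwise. For a refinement round, let $\Omega_\fa$ be the disjoint union of
\begin{itemize}
\item one copy of $\CP_\fa$ for each map $\pi$ and one for each number in $\{0,\dots,n\}$,
\item the sets $\CP_{\fa-j}$, where $\fa-j$ arises by deleting the $j$-th entry of the base,
\item one extra element, and
\item the set of all $(S,Q)$ such that $S\in\CP_\fa$ is narrow and $Q$ is a component of $S$.
\end{itemize}
For each summand we need a solvable coset that contains all bijections induced by isomorphisms $\fa\to\fa'$. For the first three kinds, we already have one. For the last, equip the components of each narrow $S$ with their majority tournament, which has at most $t$ vertices. Assign the empty tournament to all other classes. Compute the isomorphism sets between all these tournaments, and apply Lemma~\ref{lem:wreath} to $\Lambda_{\fa,\fa'}$. The direct product of the cosets for all summands is a solvable coset from $\Omega_\fa$ to $\Omega_{\fa'}$.

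The data (R1)--(R5) of a new class form a subset of $\Omega_\fa$, where the extra element records the bit in (R4). Distinct classes give distinct subsets. So the new classes are the hyperedges of an isomorphism-invariant hypergraph on $\Omega_\fa$ of size $n^{O(1)}$. By Theorem~\ref{thm:solvable}, we can compute the hypergraph isomorphisms within the product coset. Their action on the hyperedges is the new coset $\Lambda_{\fa,\fa'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\le n_0$ we use exhaustive search. Otherwise we apply Lemma~\ref{lem:refine}, answering its calls recursively, and distinguish two cases.

\emph{Case 1: in one of the tournaments, say $T_1$, the closure of some base contains all vertices.}
Enumerate this base to obtain $\fa$. Go through all $\fa'=(T_2,\bar b')$ whose base has the same size and has closure $V(T_2)$. By Theorem~\ref{thm:solvable}, restrict $\Lambda_{\fa,\fa'}$ to the bijections that map classes of vertices to classes of vertices. These classes are singletons. So we obtain a solvable coset from $V(T_1)$ to $V(T_2)$ that contains all isomorphisms $\fa\to\fa'$. Intersect it with $\Iso(T_1,T_2)$, again by Theorem~\ref{thm:solvable}. The union of the results is $\Iso(T_1,T_2)$. If $\Gamma_j\theta_j$ are the nonempty results, then $\Aut(T_1)$ is generated by the groups $\Gamma_j$ and the elements $\theta_j\theta_1^{-1}$.

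\emph{Case 2: there is no such base.}
By Theorem~\ref{thm:structure}, neither family is primitive. We define an isomorphism-invariant partition $\CQ_i$ of $V(T_i)$ into at least two parts of odd size, not all of them singletons. If $V(T_i)$ is not an $\emptyset$-class, take the $\emptyset$-classes of vertices. Otherwise let $G$ be the union of the non-diagonal $\emptyset$-classes of pairs that have degree at most $t$. This relation is nonempty and symmetric, and we take its components. They have equal size, which divides the odd number $n$. By Lemma~\ref{lem:odd}, the set $\cl(\{b\})$ is closed under taking neighbors in $G$, for every vertex $b$. So $G$ is not connected.

If the multisets of part sizes of $\CQ_1$ and $\CQ_2$ differ, we return the empty set. If not all parts have the same size, split each $T_i$ into the union of its smallest parts and the rest. Two recursive calls, on $n_1$ and $n_2$ vertices with $n_1+n_2=n$, give a product coset that contains $\Iso(T_1,T_2)$.

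Otherwise each $\CQ_i$ has $r$ parts of size $n/r$, where $2\le r\le n/3$. We recursively compute the isomorphisms between the majority tournaments on $\CQ_1$ and $\CQ_2$. We also compute the isomorphisms between the subtournaments induced by any two of the $2r$ parts. Lemma~\ref{lem:wreath} then gives a solvable coset that contains $\Iso(T_1,T_2)$. In both situations, Theorem~\ref{thm:solvable} completes the computation.

\emph{Running time.}
Let $\tau(n)$ be the maximal running time on tournaments with at most $n$ vertices. For an absolute constant $c_0$, the time spent on an input with $n>n_0$ vertices is at most
\[n^{c_0\sqrt{\log n}}\,\tau(\lfloor t\rfloor)+\max\big\{\tau(n_1)+\tau(n_2),\ 4r^2\tau(n/r)+\tau(r)\big\}.\]
The maximum ranges over $n_1,n_2\ge1$ with $n_1+n_2=n$ and over divisors $r$ of $n$ with $2\le r\le n/3$. We show by induction that $\tau(n)\le Cn^{c\sqrt{\log n}}$, where $c=100(c_0+1)$ and $C=\tau(n_0)$. Write $e=c\sqrt{\log n}$. The first summand is at most $Cn^{c_0\sqrt{\log n}+0.99e}\le Cn^{e-1}$. Furthermore,
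\[n_1^e+n_2^e\le n(n-1)^{e-1}\le n^e-n^{e-1},\qquad4r^2(n/r)^e+r^e\le(2^{4-e}+3^{-e})\,n^e\le n^e-n^{e-1}.\]
So the total is at most $Cn^e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tww}]
Theorem~\ref{thm:main} extends to vertex-colored tournaments. Apply it to each pair of corresponding color classes, and then apply Theorem~\ref{thm:solvable} to the product of the resulting cosets. So each of the $n^{O(1)}$ computations in Theorem~\ref{thm:gn} takes time $(2k+1)^{O(\sqrt{\log(2k+1)})}$. If $k$ is not given, we try $k=1,2,\dots$ until the algorithm returns an isomorphism set.
\end{proof}

\section{Conclusion}

We have lowered the exponent for tournament isomorphism to $O(\sqrt{\log n})$, and with it the dependence on the twin width to $k^{O(\sqrt{\log k})}$. By Theorem~\ref{thm:gn}, a polynomial dependence on $k$ is equivalent to a polynomial-time algorithm for all tournaments. This remains open.

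The algorithm itself is not tied to the square root. If Theorem~\ref{thm:structure} holds with a smaller nondecreasing function $K(n)\ge4$, then Section~\ref{sec:alg} gives running time $n^{O(K(n))}$. So a constant base size would put TI in polynomial time. Such a statement would resemble the schemes conjecture from polynomial factoring \cite{IvanyosKS09}. Our proof meets the square root in two separate places. Section~\ref{sec:triangles} needs order $D$ vertices to reach density $2^{-D}$, and Lemma~\ref{lem:sparse} needs $D^2=O(\log n)$. Since shrinking a class takes order $(\log n)/D$ further vertices, a smaller exponent along these lines requires an improvement in both places.

\end{document}
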